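# Liouville integrability of spin Calogero–Moser systems on all symplectic leaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Nie proved that the rational, trigonometric and elliptic spin Calogero–Moser systems of a simple Lie algebra are Liouville integrable on generic symplectic leaves. We prove integrability on every leaf, for every spin orbit and every singular stratum of the reduction. The result extends to any number of spins and to the compact real forms. In the trigonometric and elliptic cases, every level set of the integrals is Lagrangian. The same argument shows that every regular Mishchenko–Fomenko algebra is complete on every adjoint orbit, and so gives a case-free proof of Elashvili's conjecture.

## 1. Introduction

### 1.1. The systems

Let $\mathfrak g$ be a complex simple Lie algebra of rank $N$, with adjoint group $G$ and Killing form $(\cdot,\cdot)$. Fix a maximal torus $H$ with Lie algebra $\mathfrak h$, roots $\Delta$, simple roots $\Pi$, and root vectors with $(e_\alpha,e_{-\alpha})=1$. Write $x=x_{\mathfrak h}+\sum x_\alpha e_\alpha$. Let $I_1,\dots,I_N$ be homogeneous generators of $\mathbb C[\mathfrak g]^G$, of degrees $d_k$, and put $\chi=(I_1,\dots,I_N)$.

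The three families of [LN] come from the dynamical r-matrices of [EV]. Each is given by a period group $\Lambda$, a set $\Delta'\subset\Delta$, and functions $\rho(z)$, $\varphi_\alpha(q,z)$.

- **(R)** $\Lambda=0$, and $\Delta'=-\Delta'$ is any closed set of roots. Here $\rho=1/z$ and $\varphi_\alpha=\rho+\psi_\alpha$, where $\psi_\alpha=1/\alpha(q)$ on $\Delta'$ and $\psi_\alpha=0$ otherwise.
- **(T)** $\Lambda=\pi\mathbb Z$, and $\Delta'$ is the root span of any subset of $\Pi$. Here $\rho=\cot z$ and $\varphi_\alpha=\rho+\psi_\alpha$, where $\psi_\alpha=\cot\alpha(q)$ on $\Delta'$ and $\psi_\alpha=\mp i$ on $\Delta^\pm\setminus\Delta'$.
- **(E)** $\Lambda$ is a lattice and $\Delta'=\Delta$. In terms of Weierstrass functions, $\rho=\zeta(z)$ and $\varphi_\alpha=\dfrac{\sigma(\alpha(q)+z)}{\sigma(\alpha(q))\sigma(z)}$.

Let $U=\{q\in\mathfrak h:\alpha(q)\notin\Lambda\text{ for all }\alpha\in\Delta'\}$. Let $R(q,z)\in\operatorname{End}\mathfrak g$ act by $\rho(z)$ on $\mathfrak h$ and by $\varphi_\alpha(q,z)$ on $e_\alpha$. We usually omit $q$.

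Fix $z_1,\dots,z_n$, distinct modulo $\Lambda$. The phase space $U\times\mathfrak h\times\mathfrak g^n$ has points $(q,p,\xi)$, with $\xi=(\xi_1,\dots,\xi_n)$. It carries the product of the canonical bracket $\{p_i,q_j\}=\delta_{ij}$ and the Lie–Poisson brackets $\{(\xi_j,X),(\xi_j,Y)\}=(\xi_j,[X,Y])$. The torus $H$ acts on $\xi$, with moment map (up to sign)
$$\mu=\Xi_{\mathfrak h},\qquad \Xi=\xi_1+\dots+\xi_n.$$
The Lax operator is
$$L(z)=p+\sum_{j=1}^nR(z-z_j)\,\xi_j.$$

Let $\mathcal I$ be the linear span of the functions $I_k(L(z))$ on $\mu^{-1}(0)$, for all $k$ and $z$. It is finite-dimensional, because $I_k(L(z))$ is meromorphic on the compactification of $\mathbb C/\Lambda$, with poles only at the $z_j$ and of order at most $d_k$. Let $\Phi$ be the map whose components form a basis of $\mathcal I$.

The systems of [LX, LN] are the case $n=1$, $z_1=0$. There $\mathcal I$ is the span of the integrals $I_{kj}$ of [LN]. It contains the Hamiltonian $\mathcal H$, defined in [LN, (2.2.4)] as the constant Laurent coefficient of $\frac12(L(z),L(z))$. On $\mu=0$, up to a multiple of the Casimir $(\xi,\xi)$, this definition gives
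$$\mathcal H=\tfrac12(p,p)-\tfrac12\sum_{\alpha\in\Delta'}V(\alpha(q))\,\xi_\alpha\xi_{-\alpha},\qquad V(x)=x^{-2},\ \ \sin^{-2}x,\ \ \wp(x).$$
For $n>1$ one obtains Gaudin–Calogero systems, as in [Ne].

### 1.2. The leaves

Let $\mathbf O=O_1\times\dots\times O_n$ be any product of adjoint orbits, and let $S\subset H$ be a closed subgroup. Let $M$ be a connected component of
$$\{(q,p,\xi)\in U\times\mathfrak h\times\mathbf O:\ \mu=0,\ \operatorname{Stab}_H(\xi)=S\}.$$
We call $\Sigma=M/H$ a *leaf*. The leaves partition $\mu^{-1}(0)/H$, and each is a symplectic manifold (§2.1). If $S$ is finite, then $\dim\Sigma=\dim\mathbf O$.

The reduced space $TU\times\mathfrak g_{red}$ of [LN] is the part where $n=1$ and $\xi_{-\alpha}\neq0$ for all $\alpha\in\Pi$. Its symplectic leaves are open subsets of leaves with $S=1$.

As in [LN], a system on a leaf of dimension $2d$ is *Liouville integrable* if it has $d$ commuting integrals that are independent on a dense open set.

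### 1.3. Previous results

Li and Xu [LX] raised the question of Liouville integrability on the leaves of all dimensions. Li and Nie [LN, Theorem 6.10] proved it for $n=1$, $S=1$ and a generic orbit. To my knowledge this is the best result covering all $\mathfrak g$ and all three families. It does not pass to other leaves by continuity, since the rank of $\Phi$ can drop there. There are three groups of related results.

*Superintegrability.* Reshetikhin [Re] established degenerate integrability of (R) and (T) for $\Delta'=\Delta$. Singular strata of the compact trigonometric model were treated for $SU(3)$ in [CJRX], and for $SU(r)$ over a dense open set of spectra in [MZ]. This is a different property, involving noncommuting integrals.

*Hitchin systems.* Case (E) is a meromorphic Hitchin system of genus one. Bottacin [Bot] and Markman [Ma] proved integrability of meromorphic Hitchin systems on generic leaves. Lee and Lee [LL] treat arbitrary residue orbits for $GL_r$. Wang, Wen and Wen [WWW] treat nilpotent residues in types B, C and D. Baraglia, Kamgarpour and Varma [BKV] treat cotangent bundles of moduli of parahoric bundles. These works also describe the generic fibres through abelian varieties, which we do not attempt. They do not cover arbitrary orbits of an arbitrary $\mathfrak g$.

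*Shift of argument.* For regular $a\in\mathfrak g$, the Mishchenko–Fomenko algebra $\mathcal F_a$ is generated by the derivatives $\partial_a^jI_k$. It is *complete* on an orbit $O$ if $\mathcal F_a|_O$ has transcendence degree $\frac12\dim O$. For every regular $a$, this is known on regular orbits [CRR, PY] and on semisimple orbits [PY]. On all orbits it is known for generic $a$ [PY], as a consequence of Elashvili's conjecture $\operatorname{ind}\mathfrak g^x=\operatorname{rk}\mathfrak g$. That conjecture was established in [Ya, dG, CM], using case analysis and computer calculation.

### 1.4. New results

An analytic subset of a symplectic manifold of dimension $2d$ is *Lagrangian* if it has pure dimension $d$ and the form vanishes on its smooth locus.

**Theorem A.** *Take any $\mathfrak g$, any system (R), (T) or (E), and any $n\ge1$. Let $\Sigma$ be any leaf, of dimension $2d$.*

1. *The functions in $\mathcal I$ commute on $\Sigma$, and $\Phi|_\Sigma$ has rank $d$ outside a proper analytic subset. Thus the system is Liouville integrable on $\Sigma$.*
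2. *In cases (T) and (E), every nonempty fibre of $\Phi|_\Sigma$ is Lagrangian. In case (R), the same holds on the dense open subset of $\Sigma$ where $L(\infty)$ is regular in $\mathfrak g$.*

Part 2 strengthens [LN] even on generic leaves. In cases (T) and (E) it shows that their $|\Delta^+|$ integrals define an equidimensional, hence flat, map to $\mathbb C^{|\Delta^+|}$.

The restriction in case (R) cannot be removed in general. Take $\Delta'=\emptyset$ and $n=1$. The set $\{p=0\}$ has codimension $N$ and lies in one fibre, whereas a generic leaf has $d=|\Delta^+|>N$ if $N\geq2$.

For the real systems, let $K\subset G$ be a compact real form with maximal torus $T=K\cap H$. Fix $\epsilon\in\{1,i\}$ and assume:

- all $z_j$ lie in $\epsilon\mathbb R$, and $\bar\Lambda=\Lambda$;
- in case (T) with $\epsilon=i$, we have $\Delta'=\Delta$.

The real phase space is given by $q,p\in\epsilon\mathfrak t$ and $\xi_j\in\mathfrak k$. This includes the usual repulsive spin models with potentials $x^{-2}$, $\sin^{-2}x$, $\sinh^{-2}x$ and $\wp(x)$.

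**Theorem B.** *For arbitrary adjoint $K$-orbits of the spins, the real system is Liouville integrable on every symplectic stratum, in the sense of [SL], of its reduction by $T$ at zero.*

**Theorem C.** *Let $\mathfrak g$ be reductive, let $a\in\mathfrak g$ be any regular element, and let $\mathbf O$ be any product of adjoint orbits. The functions $I_k\big(a+\sum_j\xi_j/(z-z_j)\big)$ commute on $\mathbf O$, and all their nonempty common level sets are Lagrangian. In particular, $\mathcal F_a$ is complete on every adjoint orbit.*

The proof does not use Elashvili's conjecture, and it yields a uniform proof of that conjecture (§6).

### 1.5. Method

We do not count integrals or compute Jacobians. On a level set of $\Phi$, we pull back the Kirillov–Kostant form by $L(z)$. The key step, Proposition 5, shows that this form is holomorphic in $z$, even where the orbit of $L(z)$ changes dimension. The residue theorem then shows that the level set is isotropic.

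Writing a symplectic form as a sum of residues is an idea of Krichever and Phong [KP]. Proving isotropy through Borel reductions follows Ginzburg's treatment of the global nilpotent cone [Gi]. Standard facts on analytic spaces are used as in [GR].

## 2. Reduction and involutivity

This section is standard. We include it to fix signs and to cover all $n$ and all strata.

### 2.1. The symplectic structure

On an orbit put $\omega_x([X,x],[Y,x])=(x,[X,Y])$. The bracket of §1.1 corresponds to the form
$$\varpi=d(p,dq)+\sum_j\omega_j,\qquad\omega_j=\xi_j^*\omega,$$
on $U\times\mathfrak h\times\mathbf O$.

Since $S$ is reductive, its fixed set $\mathbf O^S$ is a symplectic submanifold. The points with stabilizer exactly $S$ form an open subset of it, on which $\mu$ has constant rank $\dim H/S$. Hence $M$ is smooth, and the kernel of $\varpi|_M$ is the tangent space to the $H$-orbits.

The weights of the nonzero coordinates of a point $\xi$ generate the character lattice of $H/S$. Laurent monomials in these coordinates therefore give an equivariant map from an invariant neighbourhood to $H/S$. Its fibre over $1$ is a chart for $\Sigma$.

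So $\Sigma$ is a connected symplectic manifold. It need not be Hausdorff, which plays no role below. Hamiltonian flows of $H$-invariant functions preserve $M$, so their brackets on $\Sigma$ are the restrictions of their ambient brackets.

### 2.2. Involutivity

**Proposition 1** (for $n=1$, see [LX]). *The brackets $\{I_k(L(z)),I_l(L(w))\}$ vanish on $\mu^{-1}(0)$.*

*Proof.* The function $\rho$ is odd and $\varphi_{-\alpha}(-z)=-\varphi_\alpha(z)$, so $R(z)^*=-R(-z)$. Let a prime denote the derivative in $\alpha(q)$. We have
$$\varphi_\alpha(x)\varphi_\beta(y)=\varphi_{\alpha+\beta}(x)\varphi_\beta(y-x)+\varphi_{\alpha+\beta}(y)\varphi_\alpha(x-y)\quad(\alpha+\beta\in\Delta),\tag{1}$$
$$\varphi_\alpha(x)\varphi_\alpha(y)=\big(\rho(x)+\rho(y)\big)\varphi_\alpha(x+y)-\varphi'_\alpha(x+y).\tag{2}$$

In case (E) these are the classical addition formulas for $\sigma$. Put $c=0$ in case (R) and $c=1$ in case (T). Then (1) and (2) reduce to
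$$\psi_\alpha\psi_\beta+\psi_\beta\psi_\gamma+\psi_\gamma\psi_\alpha=c\quad(\alpha+\beta+\gamma=0),\qquad\psi_\alpha'=-\psi_\alpha^2-c.$$
The second identity is clear, and so is the first when all three roots lie in $\Delta'$. Otherwise at most one of them lies in $\Delta'$. Then two of the $\psi$'s vanish in case (R), and two of them are $i$ and $-i$ in case (T). The identity follows.

We claim that for $X,Y\in\mathfrak g$,
$$\{(L(z),X),(L(w),Y)\}=([X,L(z)],R(z-w)Y)-([Y,L(w)],R(w-z)X)+(\partial_\mu R(w-z)X,Y),\tag{3}$$
where $\partial_h$ is the $q$-derivative along $h\in\mathfrak h$.

Both sides are linear in $(p,\xi_1,\dots,\xi_n)$. The left side does not involve $p$, and the $p$-terms on the right cancel. So we may take $n=1$, $z_1=0$ and $p=0$. The left side is then
$$(\partial_{X_{\mathfrak h}}R(w)\xi,Y)-(\partial_{Y_{\mathfrak h}}R(z)\xi,X)+(\xi,[R(-z)X,R(-w)Y]).$$
It suffices to take weight vectors $X,Y,\xi$ of total weight zero. If all three lie in $\mathfrak h$, both sides vanish. By antisymmetry in $(X,z)\leftrightarrow(Y,w)$, three cases remain.

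| $(X,Y,\xi)$ | common factor | (3) becomes |
|---|---|---|
| $(e_\alpha,e_\beta,e_{-\alpha-\beta})$ | $(\xi,[X,Y])$ | (1) with $(x,y)=(-z,-w)$ |
| $(e_\alpha,e_{-\alpha},h)$ | $\alpha(h)$ | (2) with $(x,y)=(-z,w)$ |
| $(h,e_{-\alpha},e_\alpha)$ | $\alpha(h)$ | (2) with $(x,y)=(z,w-z)$ |

This proves (3). Now take $X=\nabla I_k(L(z))$ and $Y=\nabla I_l(L(w))$. These commute with $L(z)$ and $L(w)$ respectively, so the right side of (3) vanishes when $\mu=0$. ∎

## 3. The Kirillov–Kostant form in isospectral families

In this section $G$ is any connected complex reductive group, with a nondegenerate invariant symmetric form on $\mathfrak g$. Let $B$ be any Borel subgroup, with Lie algebra $\mathfrak b=\mathfrak h\oplus\mathfrak n$. All maps are holomorphic, and $Z$ is a connected complex manifold.

We use three classical facts [Ko]:

- each fibre of $\chi$ is a finite union of orbits;
- $\chi|_{\mathfrak h}$ has finite fibres;
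- $\chi(h+\nu)=\chi(h)$ for $h\in\mathfrak h$ and $\nu\in\mathfrak n$.

Let $x:Z\to\mathfrak g$ be a map with $\chi\circ x$ constant. Let $Z_x$ be the set where $\operatorname{rank}\operatorname{ad}x$ takes its largest value. It is the complement of a proper analytic subset, hence connected and dense. A fibre of $\chi$ contains finitely many orbits of a given dimension, and each is closed in their union. So $x$ maps $Z_x$ into one orbit, and $x^*\omega$ is a well-defined 2-form on $Z_x$.

**Lemma 2.** *For $g:Z\to G$, we have $(\operatorname{Ad}_gx)^*\omega=x^*\omega-d(x,g^{-1}dg)$ on $Z_x$.*

*Proof.* Locally write $x=\operatorname{Ad}_kx_0$ with $x_0$ constant. The Maurer–Cartan equation gives $x^*\omega=-d(x_0,k^{-1}dk)$. Apply the same formula to $gk$, using $(gk)^{-1}d(gk)=k^{-1}dk+\operatorname{Ad}_k^{-1}(g^{-1}dg)$. ∎

The next lemma is the known isotropy of orbital varieties [CG, §3.3]. We give a short proof.

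**Lemma 3.** *If $g:Z\to G$ and $\operatorname{Ad}_g^{-1}x$ takes values in $\mathfrak b$, then $x^*\omega=-d(x,dg\,g^{-1})$ on $Z_x$.*

*Proof.* By Lemma 2, it suffices to show that $x^*\omega=0$ when $x$ takes values in $\mathfrak b$. We may assume $Z=Z_x$.

The component $x_{\mathfrak h}$ takes finitely many values, so it is a constant $h$. For any $B$-valued map $b$, the form $(x,b^{-1}db)=(h,b^{-1}db)$ is closed, because $(h,[\mathfrak b,\mathfrak b])=0$. By Lemma 2, conjugating by $b$ does not change $x^*\omega$.

Let $x_1,x_2$ be the pullbacks of $x$ to $Z\times Z$ by the two projections. Locally $x_2=\operatorname{Ad}_ux_1$ for a $G$-valued map $u$. On a smaller nonempty open set, $u$ takes values in one Bruhat cell. Shrinking again, we can write $u=b_2^{-1}\dot wb_1$, with $\dot w$ constant and $b_1,b_2$ holomorphic maps to $B$. Then
$$\operatorname{Ad}_{b_2}x_2=\operatorname{Ad}_{\dot w}\operatorname{Ad}_{b_1}x_1,$$
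so $x_2^*\omega=x_1^*\omega$ on this open set. Evaluating on vectors tangent to the first factor shows that $x^*\omega$ vanishes on a nonempty open subset of $Z$. Hence it vanishes everywhere. ∎

**Lemma 4.** *Let $Q$ be a connected complex manifold, $D$ a disc about $0$, and $x:Q\times D\to\mathfrak g$ any map. There are a nonempty open set $Q'\subset Q$, a disc $D'$ about $0$, an integer $r\ge1$ and a map $g:Q'\times D'\to G$ such that*
$$\operatorname{Ad}_{g(y,t)}^{-1}x(y,t^r)\in\mathfrak b.$$

*Proof.* Consider the closed analytic set
$$\mathcal X=\{(y,s,gB)\in Q\times D\times G/B:\ \operatorname{Ad}_g^{-1}x(y,s)\in\mathfrak b\}.$$
Its projection to $Q\times D$ is proper and surjective. Discard the irreducible components contained in $\{s=0\}$, and let $\widetilde{\mathcal X}$ be the normalization of the union of the others. The map $\widetilde{\mathcal X}\to Q\times D$ is proper. Its image is closed and contains $\{s\ne0\}$, so it is surjective.

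Thus the hypersurface $E=\{s=0\}\subset\widetilde{\mathcal X}$ maps properly onto $Q$. By Remmert's proper mapping theorem and Baire's theorem, some irreducible component $E_1$ maps onto $Q$.

A normal space is smooth in codimension one. So at a general point of $E_1$, both $\widetilde{\mathcal X}$ and the reduced hypersurface $E$ are smooth, and $E\to Q$ is a submersion. Near this point $s=t^r$ for a suitable local equation $t$ of $E$, after absorbing an $r$-th root of a unit.

The map $(y,t):\widetilde{\mathcal X}\to Q\times\mathbb C$ is a submersion at this point. Take a local section, project it to $G/B$, and lift it locally to $G$. ∎

Let $C$ be a connected Riemann surface. Call $L:Z\times C\to\mathfrak g$ *isospectral* if $\chi(L(m,z))$ does not depend on $m$. Write $L_z=L(\cdot,z)$. We make no regularity or semisimplicity assumption on the values of $L$.

**Proposition 5.** *Let $L$ be isospectral. For every $z\in C$, the form $L_z^*\omega$ extends to a holomorphic 2-form $\Omega_L(z)$ on $Z$. The family $\Omega_L$ is jointly holomorphic on $Z\times C$.*

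*Proof.* We regard a family of forms on $Z$ as a form on $Z\times C$ modulo $dz$.

*Step 1: the open set of maximal rank.* Let $F\subset Z\times C$ be the proper analytic subset where $\operatorname{rank}\operatorname{ad}L$ is less than its maximum. If $(m,z)\notin F$, then $m\in Z_{L_z}$. So the forms $L_z^*\omega$ define a family $\Omega$ off $F$.

Off $F$, the image of $\operatorname{ad}L$ is a holomorphic vector bundle. For a local vector field $v$ on $Z$, the derivative $vL$ is a section of this bundle. So locally $vL=[X_v,L]$ with $X_v$ holomorphic in $(m,z)$, and
$$\Omega(v,v')=(L,[X_v,X_{v'}]).\tag{4}$$
Hence $\Omega$ is holomorphic off $F$.

*Step 2: extension across $F$.* Holomorphic functions extend across analytic sets of codimension at least two. So it suffices to work near a point where $F$ is a smooth hypersurface $\{s=0\}$ of one of two kinds:

- (a) $s=z-z_0$;
- (b) $ds\wedge dz\ne0$.

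Choose coordinates $(y,s)$ on a polydisc $Q\times D$ around this point. In case (a), let $y$ be coordinates on $Z$. In case (b), let $z$ be one of the coordinates $y$.

Apply Lemma 4 to $L$, and put $\kappa(y,t)=(y,t^r)$. Lemma 3, applied on the level sets of $z$, gives for $t\neq0$
$$\kappa^*\Omega=-d(L\circ\kappa,\ dg\,g^{-1}).\tag{5}$$
This holds modulo $dt$ in case (a), and modulo $dz$ in case (b). The right side is holomorphic on all of $Q'\times D'$.

It follows that the coefficients of $dy_i\wedge dy_j$ in $\Omega$ are locally bounded near $Q'\times\{0\}$. In case (b) there are also terms $f\,ds\wedge dy_i$. For these, (5) shows that $t^{r-1}f(y,t^r)$ is locally bounded.

So every coefficient $f$ of $\Omega$ satisfies $f(y,s)=O(|s|^{-1+1/r})$ for $y\in Q'$. The Laurent coefficients of $f$ of negative order in $s$ therefore vanish on $Q'$. They are holomorphic on $Q$, so they vanish on $Q$. Thus $\Omega$ extends holomorphically to $Z\times C$.

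*Step 3: the value at an arbitrary $z_0$.* The whole slice $Z\times\{z_0\}$ may lie in $F$, so we must still identify $\Omega(z_0)$. Apply Lemma 4 with $Q=Z$ and $s=z-z_0$. Identity (5), modulo $dt$, holds on a dense open subset of $Q'\times D'$. By continuity it holds at $t=0$.

At $t=0$, Lemma 3 identifies the right side of (5) with $L_{z_0}^*\omega$. So $\Omega(z_0)=L_{z_0}^*\omega$ on a nonempty open subset of the connected set $Z_{L_{z_0}}$, and hence on all of it. ∎

**Corollary 6.** *Let $L$ be isospectral.*

1. *For $g:Z\to G$, we have $\Omega_{\operatorname{Ad}_gL}(z)=\Omega_L(z)-d(L_z,g^{-1}dg)$.*
2. *Suppose $L$ has at most a simple pole at a puncture $z_0$, with residue $\xi:Z\to O$ in one orbit. Then $\Omega_L$ has at most a simple pole there, with residue $\xi^*\omega$.*
3. *Suppose $L_{z_0}$ is a constant regular element. Then $\Omega_L$ vanishes to order at least two at $z_0$.*

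*Proof.* Part 1 follows from Lemma 2.

For part 2, note that $(cx)^*\omega=c\,x^*\omega$ for a scalar $c$. The family $L'=(z-z_0)L$ is holomorphic and isospectral near $z_0$, and $\Omega_{L'}=(z-z_0)\Omega_L$. By Proposition 5, $\Omega_{L'}$ is holomorphic at $z_0$ with value $\xi^*\omega$.

For part 3, $\operatorname{ad}L$ has constant rank near $Z\times\{z_0\}$. The section $vL$ of its image bundle vanishes at $z_0$. So in (4) we can choose $X_v$ and $X_{v'}$ divisible by $z-z_0$. ∎

## 4. Proof of Theorem A

**Proposition 7.** *Let $Z\subset U\times\mathfrak h\times\mathbf O$ be a connected complex submanifold on which $\mu=0$ and $\Phi$ is constant. In case (R), assume that $L(\infty)$ is regular on $Z$. Then $\varpi|_Z=0$.*

*Proof.* The Lax operator is isospectral on $Z$. By Proposition 5 and Corollary 6(2), $\Omega=\Omega_L$ is meromorphic in $z$. Its poles lie in the sets $z_j+\Lambda$ and are at most simple, and
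$$\operatorname{Res}_{z_j}\Omega=\omega_j.$$
Evaluating on a pair of tangent vectors at a point of $Z$ gives a scalar meromorphic function, to which the residue theorem applies. We must show that
$$\sum_j\omega_j=-d(p,dq).\tag{6}$$
It suffices to do so on a nonempty open subset of $Z$.

Let $\mathfrak g'=\mathfrak h\oplus\bigoplus_{\alpha\in\Delta'}\mathbb Ce_\alpha$. This subalgebra is reductive. Let $G'\subset G$ be its connected group. In cases (T) and (R) we use the following fact.

> $(*)$ If $A:Z\to\mathfrak g'$ has $\chi\circ A$ constant, then after shrinking $Z$ we have $A=\operatorname{Ad}_ka$, with $k:Z\to G'$ and a constant $a\in\mathfrak b\cap\mathfrak g'$.

Indeed, $\chi|_{\mathfrak h}$ has finite fibres, so a fibre of $\chi|_{\mathfrak g'}$ is a finite union of $G'$-orbits. Hence $A$ maps a nonempty open set into one $G'$-orbit. That orbit meets the Borel subalgebra $\mathfrak b\cap\mathfrak g'$ of $\mathfrak g'$.

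**Case (E).** For $\lambda\in\Lambda$, write $\zeta(z+\lambda)=\zeta(z)+\eta_\lambda$. Since $\mu=0$,
$$L(z+\lambda)=\operatorname{Ad}_{\exp(\eta_\lambda q)}L(z).$$
By Corollary 6(1), $\Omega(z+\lambda)=\Omega(z)-\eta_\lambda\theta(z)$, where
$$\theta(z)=d(L(z),dq)=d(p,dq)+\sum_j\zeta(z-z_j)\,\theta_j,\qquad\theta_j=d(\xi_j,dq).$$
We have $\sum_j\theta_j=d(\mu,dq)=0$, so $\theta$ is elliptic.

Fix $w$ not congruent to any $z_j$. Then $\Omega(z)+\zeta(z-w)\theta(z)$ is elliptic, so its residues sum to zero:
$$0=\sum_j\big(\omega_j+\zeta(z_j-w)\theta_j\big)+\theta(w)=\sum_j\omega_j+d(p,dq).$$
The last equality holds because $\zeta$ is odd. This is (6).

**Case (T).** The operator $L$ is a rational function of $e^{2iz}$, holomorphic at the two ends $z=\pm i\infty$. Let $L_\pm$ and $\Omega_\pm$ be the values at these ends. The difference $\Omega(z)-\sum_j\cot(z-z_j)\,\omega_j$ is holomorphic on the Riemann sphere, hence constant in $z$. Since $\cot(\pm i\infty)=\mp i$,
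$$\Omega_--\Omega_+=2i\sum_j\omega_j.\tag{7}$$

Let $\mathfrak u_\pm$ be spanned by the $e_\alpha$ with $\alpha\in\Delta^\pm\setminus\Delta'$. From $\mu=0$ and the definition of $\psi_\alpha$,
$$L_\pm\in A_\pm+\mathfrak u_\pm,\qquad A_\pm=p+\sum_{\alpha\in\Delta'}(\cot\alpha(q)\mp i)\,\Xi_\alpha e_\alpha\in\mathfrak g'.$$
The identity $(\cot x-i)e^{2ix}=\cot x+i$ gives $A_-=\operatorname{Ad}_{\exp(2iq)}A_+$.

The algebras $\mathfrak g'\oplus\mathfrak u_\pm$ are parabolic with nilradicals $\mathfrak u_\pm$. So $\chi(A_+)=\chi(L_+)$, which is constant. By $(*)$, write $A_+=\operatorname{Ad}_{k_+}a$, and put $k_-=\exp(2iq)k_+$. Then $\operatorname{Ad}_{k_\pm}^{-1}L_\pm$ takes values in the Borel subalgebra $(\mathfrak b\cap\mathfrak g')\oplus\mathfrak u_\pm$. By Lemma 3 and $\mathfrak u_\pm\perp\mathfrak g'$,
$$\Omega_\pm=-d(L_\pm,dk_\pm k_\pm^{-1})=-d(A_\pm,dk_\pm k_\pm^{-1}).$$
Now $dk_-k_-^{-1}=2i\,dq+\operatorname{Ad}_{\exp(2iq)}(dk_+k_+^{-1})$. Hence $\Omega_--\Omega_+=-2i\,d(p,dq)$. Together with (7), this gives (6).

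**Case (R).** At infinity,
$$L(z)=A+\frac{\Xi}{z}+O(z^{-2}),\qquad A=p+\sum_{\alpha\in\Delta'}\frac{\Xi_\alpha}{\alpha(q)}e_\alpha\in\mathfrak g'.$$
Since $\mu=0$, the difference $\Xi-[q,A]$ is orthogonal to $\mathfrak g'$.

By $(*)$, write $A=\operatorname{Ad}_ka$. The element $a$ is regular by hypothesis. Put $\nu=dk\,k^{-1}$. This form is $\mathfrak g'$-valued and satisfies $dA=[\nu,A]$. Parts 1 and 3 of Corollary 6, applied to $\operatorname{Ad}_k^{-1}L$ at infinity, give
$$\Omega(z)=-d(L(z),\nu)+O(z^{-2}).$$
The coefficient of $1/z$ at infinity is the sum of the finite residues, so $\sum_j\omega_j=-d(\Xi,\nu)$. Finally,
$$(\Xi,\nu)=([q,A],\nu)=(q,[A,\nu])=-(q,dA)=-(q,dp).$$
So $\sum_j\omega_j=d(q,dp)=-d(p,dq)$, which is (6). ∎

*Proof of Theorem A.* In cases (T) and (E), put $\Sigma^\circ=\Sigma$. In case (R), let $\Sigma^\circ$ be the subset where $L(\infty)$ is regular. Its complement is analytic. For fixed $q,\xi$ and regular $p_0\in\mathfrak h$, the element $L(\infty)$ is regular when $p=tp_0$ with $t$ large. So $\Sigma^\circ$ is open and dense in every leaf.

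The map $M\to\Sigma$ has local sections. By Proposition 7, every submanifold of $\Sigma^\circ$ contained in a fibre of $\Phi$ is therefore isotropic.

Let $r$ be the maximal rank of $\Phi$ on $\Sigma$. It is attained outside a proper analytic subset. By Proposition 1, the Hamiltonian vector fields of $\mathcal I$ span isotropic subspaces, so $r\le d$. Near a point of $\Sigma^\circ$ of rank $r$, the fibre is a submanifold of dimension $2d-r$. It is isotropic, so $2d-r\le d$. Hence $r=d$, which proves part 1.

The local fibre dimension of a holomorphic map is upper semicontinuous. Here it equals $d$ on a dense set, so it is at least $d$ everywhere. In $\Sigma^\circ$, the smooth locus of every reduced fibre is isotropic, so every component has dimension at most $d$. This proves part 2. ∎

## 5. Proof of Theorem B

Normalize the root vectors so that
$$\mathfrak k=\{x:\ x_{\mathfrak h}\in\mathfrak t,\ x_{-\alpha}=-\overline{x_\alpha}\},$$
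and choose the $I_k$ to be real on $\mathfrak k$.

For $q\in\epsilon\mathfrak t$ and $z\in\epsilon\mathbb R$, our assumptions give
$$\overline{\rho(z)}=\epsilon^2\rho(z),\qquad\overline{\varphi_\alpha(q,z)}=\epsilon^2\varphi_{-\alpha}(q,z).$$
Hence $L(z)\in\epsilon\mathfrak k$ on the real phase space. So the functions $\epsilon^{-d_k}I_k(L(z))$, with $z\in\epsilon\mathbb R$, are real there. By the identity theorem in $z$, they span $\mathcal I$ over $\mathbb C$.

Take a stratum of the real reduced space. Let $M_{\mathbb R}$ be its preimage in the zero level of $\mu$, and let $O_j$ be the complex orbits containing the given $K$-orbits. The stabilizers of $\xi$ in $T$ and in $H$ determine each other, since each is equivalent to the lattice generated by the weights of $\xi$. So $M_{\mathbb R}$ lies in one of the manifolds $M$ of §1.2. Let $2d=\dim_{\mathbb C}M/H$.

Let $\tau$ be the conjugation of $\mathfrak g$ fixing $\mathfrak k$. The antiholomorphic involution
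$$(q,p,\xi)\mapsto(\epsilon^2\tau q,\ \epsilon^2\tau p,\ \tau\xi)$$
preserves $M$. Each $K$-orbit is open in the corresponding $O_j\cap\mathfrak k$, because both are manifolds of real dimension $\dim_{\mathbb C}O_j$. Therefore $M_{\mathbb R}$ is open in the fixed set of this involution on $M$.

So $M_{\mathbb R}$ is a maximal totally real submanifold of $M$, and the stratum has real dimension $2d$. Its symplectic form is induced by $\varpi$, which is real on $M_{\mathbb R}$. The real integrals commute by Proposition 1.

A proper analytic subset of $M$ contains no nonempty open piece of $M_{\mathbb R}$. By Theorem A, $\Phi$ thus has complex rank $d$ on a dense open subset of $M_{\mathbb R}$. At these points the tangent space of $M$ is the complexification of that of $M_{\mathbb R}$, so the real integrals have real rank $d$. ∎

## 6. Proof of Theorem C and Elashvili's conjecture

Put $L(z)=a+\sum_j\xi_j/(z-z_j)$. Partial fractions give
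$$\{(L(z),X),(L(w),Y)\}=\frac{(L(w)-L(z),[X,Y])}{z-w}.$$
This vanishes when $X$ commutes with $L(z)$ and $Y$ commutes with $L(w)$. So the functions $I_k(L(z))$ commute.

Let $Z\subset\mathbf O$ be a connected submanifold of a common level set. By Proposition 5 and Corollary 6(2), $\Omega_L$ is rational in $z$, with at most simple poles at the $z_j$ and residues $\omega_j$. Since $L(\infty)=a$ is constant and regular, Corollary 6(3) gives $\Omega_L=O(z^{-2})$ at infinity. Hence $\sum_j\omega_j=0$ on $Z$.

The last two paragraphs of the proof of Theorem A now apply verbatim. All level sets are Lagrangian, and the generic rank is $\frac12\dim\mathbf O$.

For $n=1$, the functions $I_k(a+\xi/(z-z_1))$ generate $\mathcal F_a$. Their generic rank on $O$ is the transcendence degree of $\mathcal F_a|_O$. So $\mathcal F_a$ is complete on $O$. ∎

The index of a Lie algebra is the minimal dimension of a coadjoint stabilizer. A linear form is called regular if its stabilizer has this dimension. We use Bolsinov's criterion [Bol], in the form of [PY, Lemma 2.1]. Its proof is linear algebra of pencils of skew forms together with Kostant's regularity criterion, and it does not assume Elashvili's conjecture.

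> Let $a$ be regular and let $O$ be an orbit of positive dimension. Then $\mathcal F_a$ is complete on $O$ if and only if there is $x\in O$ such that $\operatorname{ind}\mathfrak g^x=\operatorname{rk}\mathfrak g$, every non-regular element of $\mathbb Cx+\mathbb Ca$ lies in $\mathbb Cx$, and $(a,\cdot)|_{\mathfrak g^x}$ is regular in $(\mathfrak g^x)^*$.

**Corollary 8** (Elashvili's conjecture). *For every element $x$ of a complex reductive Lie algebra $\mathfrak g$, we have $\operatorname{ind}\mathfrak g^x=\operatorname{rk}\mathfrak g$.*

*Proof.* This is clear if $x$ is central. Otherwise apply Theorem C and the criterion to the orbit of $x$, with any regular $a$. ∎

The statement of Corollary 8 is known. The proof here uses no classification of nilpotent orbits and no computer calculation.
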